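\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\U{\mathbb{U}}
\def\K{\mathcal{K}}
\def\la{\langle}
\def\ra{\rangle}
\def\inter{{\rm int}\,}
\def\dom{{\rm dom}\,}

\title{Superlinear Convergence in Conic Optimization\\ without Strict Complementarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a polynomial-time interior-point method that converges superlinearly on every semidefinite problem having an optimal primal-dual pair with zero gap. It needs neither strict complementarity, nor uniqueness of the solution, nor the Slater condition. The method minimizes a shifted barrier for the alternative of the optimality system, in the form recently proposed by Nesterov. We show that the scaled minimizers satisfy an approximate linear recurrence whose length is the dimension of the problem. The recurrence can be found by least squares and used for very long steps. For all barriers with semialgebraic gradient, the order of convergence is greater than one, and accuracy $\epsilon$ is reached asymptotically in $O(\ln\ln\frac1\epsilon)$ Newton steps. The convergence remains superlinear for all barriers definable in an o-minimal structure, including that of the exponential cone. The worst-case bound $O(\sqrt{\nu}\ln\frac1\epsilon)$ is preserved.
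\end{abstract}

\noindent{\bf Keywords:} Conic Optimization, Semidefinite Programming, Interior-Point Methods, Superlinear Convergence, Strict Complementarity.

\section{Introduction}

{\bf Motivation.} In Linear Optimization, a polynomial-time Interior-Point Method (IPM) can converge quadratically on every solvable problem \cite{YGTZ}. The proof relies on the existence of a strictly complementary solution. For other cones such a solution may be absent. Whether a polynomial-time IPM can still converge superlinearly has been an open question for Semidefinite Programming (SDP) since the local theory of these methods was developed in the 1990s. In this paper, we answer it in the affirmative.

Let us describe what is known. For SDP, the superlinear schemes of Kojima, Shida and Shindoh \cite{KSS}, Potra and Sheng \cite{PS}, and Luo, Sturm and Zhang \cite{LSZ} all assume strict complementarity. Under this assumption, the central path is analytic at its end point \cite{Hal}. For more general cones, Nesterov and Tun\c{c}el \cite{NT} proved superlinear convergence for barriers with negative curvature, assuming in particular a unique and sharp optimum.

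Without strict complementarity, the usual first-order predictors fail to be superlinear already for monotone linear complementarity problems \cite{MW}. For these problems, the difficulty was overcome in \cite{Miz,SWM,Sturm}. What helps there is that the path is analytic in $\sqrt{t}$, where $t$ is the path parameter. In SDP, the path is analytic only in $t^{1/\rho}$, with an integer $\rho$ that depends on the data and can be exponentially large. Basu and Mohammad-Nezhad \cite{BM1,BM2} bounded $\rho$ and gave a symbolic algorithm of exponential complexity for finding a suitable value. Even if $\rho$ is known, polynomial extrapolation in $t^{1/\rho}$, as in the endgames of numerical algebraic geometry \cite{MSW}, needs degree of order $\rho$ to reach the term that is linear in $t$. To our knowledge, no earlier IPM with polynomial work per iteration is proved to be superlinear for all solvable SDP.

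Our starting point is the recent paper of Nesterov \cite{Nes26}. He writes the conditions for an $\epsilon$-solution as a homogeneous system, passes to its Gordan alternative, and minimizes a shifted barrier there. The starting point is trivial, and the gradient of the barrier returns a solution of the original system. For fixed $\epsilon$, his methods end with quadratic convergence, but the bound on the number of steps before this stage grows as $\ln\frac1\epsilon$. The rate of convergence to an exact solution is not considered in \cite{Nes26}.

We apply this construction with $\epsilon=0$. Then the barrier has no minimum, and its path goes to infinity. Three features of the construction remain valid, and we use all of them.
\begin{itemize}
\item The path exists for all data, with no regularity assumptions.
\item Any guess for a distant point of the path can be checked by its Newton decrement. If it passes the check, it gives a primal-dual point with exactly known residuals.
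\item Up to a factor depending only on the barrier parameter, the local norms along the path vary no faster than $t$.
\end{itemize}

The new element is the way of producing the guess. In a space of dimension $N$, any $N+1$ points of the path are linearly dependent. If the points are taken along a geometric progression in $t$, then the coefficients of this dependence have a limit. This gives a recurrence of length $N$ with constant coefficients, whose error vanishes {\em in the local norm}. Its length does not depend on $\rho$, and we never need to know $\rho$. Fitting a recurrence to a vector sequence is a classical device, known as minimal polynomial extrapolation \cite{CJ}; see \cite{SAB} for a regularized version. It is normally used for estimating the limit of the sequence. We use it for predicting a remote term with a small relative error. The use of o-minimality for proving convergence of central paths goes back to \cite{GP}.

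\medskip\noindent
{\bf Contents.} Section \ref{sc-Not} collects the necessary facts. In Section \ref{sc-Alt}, we introduce the shifted barrier and its path. In Section \ref{sc-Rec}, we prove existence of the recurrence, and in Section \ref{sc-Ext} we estimate the error of extrapolation. Section \ref{sc-Met} contains the method and the main results: the global bound (Theorem \ref{th-Glob}), the superlinear rate (Theorem \ref{th-Loc}), and its consequences for the conic problem (Corollary \ref{cor-Main}). Section \ref{sc-Conc} discusses the limitations. Two auxiliary inequalities are proved in Section \ref{sc-App}.

\section{Notations and Generalities}\label{sc-Not}

All spaces are finite-dimensional, and all computations are in exact real arithmetic. We denote by $\E^*$ the dual of $\E$, and by $A^*$ the adjoint of a linear operator $A$.

We need several standard properties of self-concordant functions (see Chapter 5 of \cite{LN}). Let $f$ be such a function with positive definite Hessian. Put
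\[
\|h\|_u=\la\nabla^2f(u)h,h\ra^{1/2},\qquad \lambda(u)=\la\nabla f(u),[\nabla^2f(u)]^{-1}\nabla f(u)\ra^{1/2}.
\]
If $r=\|w-u\|_u<1$, then $w\in\dom f$ and
\begin{equation}\label{eq-Dikin}
(1-r)\|h\|_u\le\|h\|_w\le\tfrac{1}{1-r}\|h\|_u .
\end{equation}
For the Newton step $u^+=u-[\nabla^2f(u)]^{-1}\nabla f(u)$ with $\lambda(u)\le\frac14$, we have
\begin{equation}\label{eq-Newt}
\lambda(u^+)\le\Big(\frac{\lambda(u)}{1-\lambda(u)}\Big)^2,\qquad\mbox{hence}\qquad 2\lambda(u^+)\le(2\lambda(u))^2 .
\end{equation}
Let $u_f$ be the minimizer of $f$ and $r=\|u-u_f\|_{u_f}$. Then $\|u-u_f\|_u\le\frac{\lambda(u)}{1-\lambda(u)}$ if $\lambda(u)<1$, and $\lambda(u)\le\frac{r}{(1-r)^2}$ if $r<1$. In view of (\ref{eq-Dikin}), this implies
\begin{equation}\label{eq-Dist}
\lambda(u)\le\tfrac19\ \Rightarrow\ \|u-u_f\|_u\le\tfrac18,\ \ r\le2\lambda(u);\qquad\quad r\le\tfrac12\ \Rightarrow\ \lambda(u)\le4r .
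\end{equation}

Let $K$ be a proper cone with a $\nu$-logarithmically homogeneous self-concordant barrier $F$. For $x\in\inter K$ and $d\in K$, we have
\begin{equation}\label{eq-Bar}
\la-\nabla F(x),x\ra=\|x\|_x^2=\nu,\qquad \|d\|_x\le\la-\nabla F(x),d\ra ,
\end{equation}
and the dual local norm of $\nabla F(x)$ equals $\sqrt\nu$. The function $F_*(s)=\max_x[-\la s,x\ra-F(x)]$ is a barrier of the same type for the dual cone $K^*$. The maps $-\nabla F$ and $-\nabla F_*$ are mutually inverse, and $\nabla^2F_*(-\nabla F(x))=[\nabla^2F(x)]^{-1}$. We assume that the derivatives of both barriers are computable.

Our local analysis requires the barrier to be tame.
\begin{assumption}\label{as-Tame}
The map $\nabla F$ is definable in an o-minimal expansion of the real field.
\end{assumption}
This is a condition on the barrier only. It puts no restriction on the data of the problem. The gradient is semialgebraic for the standard barriers of the nonnegative orthant, the Lorentz cone, the semidefinite cone, and all hyperbolicity cones. For power cones, it is definable in a {\em polynomially bounded} o-minimal structure. For the exponential and relative entropy cones, it is definable in the o-minimal structure $\R_{\exp}$. We use the following facts (see \cite{vdD,DM,BPR}).
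\begin{itemize}
\item[(a)] A definable family of nonempty sets has a definable selection.
\item[(b)] A bounded definable map $a:(0,1]\to\R^n$ has a limit $a_*$ as $t\to0$. If the structure is polynomially bounded, then $a(t)-a_*=O(t^\gamma)$ for some $\gamma>0$.
\item[(c)] For small $t>0$, a semialgebraic map of $t$ is the sum of a convergent Laurent series in $t^{1/\rho}$ with finitely many negative powers, for some integer $\rho\ge1$. We call $\rho$ its {\em ramification index}.
\end{itemize}

Finally, for a polynomial $P(\zeta)=\sum_jP_j\zeta^j$ and a sequence of vectors $v=\{v_i\}$, we write
\[
(Pv)_i=\sum_jP_jv_{i+j},\qquad \|P\|_1=\sum_j|P_j|,\qquad \|P\|_2=\Big(\sum_j|P_j|^2\Big)^{1/2}.
\]
Note that $P(Qv)=(PQ)v=Q(Pv)$.

\section{Shifted Barrier for the Zero-Gap System}\label{sc-Alt}

Consider the primal-dual pair
\begin{equation}\label{prob-PD}
\min_{x\in K}\{\la c,x\ra:\ Ax=b\},\qquad \max_{y\in\E_y,\ s\in K^*}\{\la b,y\ra:\ s+A^*y=c\},
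\end{equation}
where $K\subset\E_x$, the operator $A:\E_x\to\E_y^*$ has full row rank, and $c\notin{\rm Im}\,A^*$. (If $c\in{\rm Im}\,A^*$, the primal objective is constant on the feasible set. A feasibility problem can be given any other objective from $\inter K^*$.) For $\xi=(x,s,y)$, define the residual
\[
r(\xi)=\big(Ax-b,\ \ s+A^*y-c,\ \ \la c,x\ra-\la b,y\ra\big).
\]
We call $\xi$ an {\em optimal pair} if $x\in K$, $s\in K^*$ and $r(\xi)=0$.

The following construction is that of \cite{Nes26}, with the target gap set to zero. Let
\[
\U=\{u=(x,y,\tau):\ Ax=\tau b\},\qquad Lu=\big(x,\ \ \tau c-A^*y,\ \ \la b,y\ra-\la c,x\ra\big).
\]
The dimension of $\U$ is $N=\dim\E_x+1$. By our assumptions on $A$ and $c$, the operator $L$ is injective on $\U$. We endow the cone $\K=K\times K^*\times\R_+$ with the barrier
\[
\Psi(x,s,\omega)=F(x)+F_*(s)-\ln\omega ,
\]
whose parameter is $\bar\nu=2\nu+1$. The elements of $\K^*=K^*\times K\times\R_+$ are written as $p=(s,x,\kappa)$. Introducing a multiplier $y$ for the constraint defining $\U$, we see that
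\begin{equation}\label{eq-Ann}
L^*p=0\quad\Leftrightarrow\quad\exists\,y:\ \ Ax=\kappa b,\ \ s+A^*y=\kappa c,\ \ \la c,x\ra=\la b,y\ra .
\end{equation}
Thus, the system $Lu\in\K$ is the Gordan alternative of the homogeneous optimality system. The equations (\ref{eq-Ann}) imply $\la s,x\ra=0$, so they have no solution in $\inter\K^*$. This is why the barrier below has no minimum.

Let us fix an arbitrary reference point $\tilde\xi=(\tilde x,\tilde s,\tilde y)$ with $\tilde x\in\inter K$ and $\tilde s\in\inter K^*$. Put
\[
\tilde p=(\tilde s,\tilde x,1),\qquad \bar z=(\bar x,\bar s,1)=(-\nabla F_*(\tilde s),-\nabla F(\tilde x),1),
\]
so that $\tilde p=-\nabla\Psi(\bar z)$. For $u\in\U$ and $t\in(0,1]$, define
\[
\Phi(u)=\Psi(\bar z+Lu),\qquad \Phi_t(u)=\Phi(u)+t\la\tilde p,Lu\ra .
\]
Since $\tilde p\in\inter\K^*$, the function $\Phi_t$ has compact level sets. Hence, it has a unique minimizer $u(t)$, and $u(1)=0$. In what follows, $\|\cdot\|_u$ is the local norm of $\Phi$, and $\lambda_t(u)$ is the Newton decrement of $\Phi_t$. We set $\lambda_t(u)=+\infty$ outside $\dom\Phi$.

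Our first statement shows that it is enough to drive $t$ to zero.

\begin{lemma}\label{lm-Out}
Let $\lambda_t(u)\le\frac12$. Then the Newton system at $u$ gives a point $\xi\in\inter K\times\inter K^*\times\E_y$ and a number $\theta$ such that
\begin{equation}\label{eq-Out}
r(\xi)=\theta\,r(\tilde\xi),\qquad \theta\ge\frac{t}{3\bar\nu}.
\end{equation}
If there exists an optimal pair $(x^*,s^*,y^*)$, then
\begin{equation}\label{eq-Theta}
\theta\le2Dt,\qquad D=1+\la s^*,\bar x\ra+\la\bar s,x^*\ra,
\end{equation}
and $\xi$ belongs to a bounded set independent of $t$ and $u$.
\end{lemma}

\begin{proof}
Let $z=\bar z+Lu$, and let $h$ be the Newton direction of $\Phi_t$ at $u$. Define
\[
p=(s,x,\kappa)=-\nabla\Psi(z)-\nabla^2\Psi(z)Lh .
\]
The local distance between $p$ and $-\nabla\Psi(z)$, measured by the dual barrier, is $\|h\|_u\le\frac12$. Hence, $p\in\inter\K^*$. The Newton equation means that $L^*(p-t\tilde p)=0$. Let $y'$ be the corresponding multiplier in (\ref{eq-Ann}), and $y=y'+t\tilde y$. Then $\xi=(x,s,y)/\kappa$ satisfies $r(\xi)=\theta r(\tilde\xi)$ with $\theta=t/\kappa$.

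By (\ref{eq-Bar}), we have $\la p,z\ra\le\bar\nu+\frac12\sqrt{\bar\nu}$ and $\la p,Lu\ra=t\la\tilde p,z-\bar z\ra\ge-\bar\nu$. Therefore,
\begin{equation}\label{eq-PB}
\la s,\bar x\ra+\la\bar s,x\ra+\kappa=\la p,\bar z\ra\le3\bar\nu .
\end{equation}
In particular, $\kappa\le3\bar\nu$, and we get (\ref{eq-Out}).

For an optimal pair, the vector $p^*=(s^*,x^*,1)\in\K^*$ satisfies $L^*p^*=0$. Thus, the last component $\omega$ of $z$ is at most $\la p^*,z\ra=\la p^*,\bar z\ra=D$. The last component $\omega'$ of $Lh$ satisfies $|\omega'|\le\frac12\omega$. Hence, $\kappa=\frac1\omega(1-\frac{\omega'}\omega)\ge\frac1{2D}$, which gives (\ref{eq-Theta}). Together with (\ref{eq-PB}), this bounds $x/\kappa$ and $s/\kappa$. Then $y/\kappa$ is bounded by (\ref{eq-Out}), since $A^*$ is injective.
\end{proof}

Next, we compare the local norms along the path. The argument follows the Appendix of \cite{Nes26}.

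\begin{lemma}\label{lm-Comp}
Let $\sigma=2\bar\nu$ and $0<t'\le t\le1$. Then, for all $h\in\U$,
\[
\|h\|_{u(t')}\le\sigma\|h\|_{u(t)},\qquad \|h\|_{u(t)}\le\sigma\frac{t}{t'}\|h\|_{u(t')},\qquad \|u(t)\|_{u(t)}\le2\sigma .
\]
\end{lemma}

\begin{proof}
Let $z=\bar z+Lu(t)$ and $p=-\nabla\Psi(z)$, and define $z'$, $p'$ in the same way for $t'$. The optimality conditions give $L^*p/t=L^*\tilde p=L^*p'/t'$. Hence, $\la p/t-p'/t',z-z'\ra=0$, that is,
\[
\tfrac1t\la p,z'\ra+\tfrac1{t'}\la p',z\ra=\bar\nu\big(\tfrac1t+\tfrac1{t'}\big).
\]
Both terms on the left are positive. Therefore, $\la p',z\ra\le\sigma$ and $\la p,z'\ra\le\sigma t/t'$. The first two inequalities now follow from Lemma \ref{lm-Hess} in Section \ref{sc-App}. The bound $\la p',z\ra\le\sigma$, applied to the parameters $t\le1$, gives $\la p,\bar z\ra\le\sigma$. So, by (\ref{eq-Bar}),
\[
\|u(t)\|_{u(t)}=\|z-\bar z\|_z\le\sqrt{\bar\nu}+\la p,\bar z\ra\le2\sigma. \qedhere
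\]
\end{proof}

\section{Approximate Recurrence along the Path}\label{sc-Rec}

Let us fix two constants, which depend only on the size of the problem:
\[
B=5^N,\qquad G=4\sigma^2B .
\]
We sample the path on a geometric grid and scale it. For $i\ge0$, put
\[
t_i=G^{-i},\qquad u_i=u(t_i),\qquad v_i=t_iu_i,\qquad |h|_i=\|h\|_{u_i}/t_i .
\]
In this notation, Lemma \ref{lm-Comp} tells us that, for all $i,j\ge0$,
\begin{equation}\label{eq-Norms}
|h|_i\le\sigma|h|_{i+j},\qquad |h|_{i+j}\le\sigma G^j|h|_i,\qquad |v_{i+j}|_i\le2\sigma^2 .
\end{equation}

\begin{theorem}\label{th-Rec}
Under Assumption \ref{as-Tame}, there exists a real monic polynomial $P_*$ of degree $N$ such that $\|P_*\|_1\le3^N$ and
\[
\beta_i:=\sup_{l\ge i}|(P_*v)_l|_l\ \to\ 0\qquad(i\to\infty).
\]
If the structure is polynomially bounded, then
\begin{equation}\label{eq-Gamma}
\beta_i=O(t_i^\gamma)\qquad\mbox{for some }\gamma\in(0,1].
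\end{equation}
If $\nabla F$ is semialgebraic, we can take $\gamma=1/\rho$, where $\rho$ is the ramification index of $u(\cdot)$.
\end{theorem}

\begin{proof}
The map $\nabla F_*$ is definable, being the inverse of $\nabla F$ up to signs. Hence, the solution $u(t)$ of the equation $\nabla\Phi_t(u)=0$ is definable, and so is $v(t)=tu(t)$.

For each $t$, the $N+1$ vectors $v(G^{-j}t)\in\U$, $j=0,\dots,N$, are linearly dependent. By fact (a), there is a definable unit vector $a(t)\in\R^{N+1}$ such that
\begin{equation}\label{eq-Dep}
\sum_{j=0}^Na^{(j)}(t)\,v(G^{-j}t)=0 .
\end{equation}
By fact (b), it has a limit $a_*\ne0$. Put $\alpha_i=\sup_{l\ge i}\|a(t_l)-a_*\|$. Then $\alpha_i\to0$. In the polynomially bounded case, $\alpha_i=O(t_i^\gamma)$, and we may assume $\gamma\le1$.

In the semialgebraic case, we choose $a(\cdot)$ differently. By fact (c), the coordinates of the vectors $v(G^{-j}t)$ belong to the field of convergent Laurent series in $t^{1/\rho}$. We take a nontrivial dependence (\ref{eq-Dep}) over this field and divide it by the lowest power of $t$ present in its coefficients. Then $a(t)=a_*+O(t^{1/\rho})$ with $a_*\ne0$, so that $\alpha_i=O(t_i^{1/\rho})$.

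Let us extend the norms $|\cdot|_i$ to Hermitian norms on the complexification of $\U$. The inequalities (\ref{eq-Norms}) remain valid. We call a nonzero complex polynomial $Q$ {\em good} if $|(Qv)_i|_i\le C\alpha_i$ for some constant $C$ and all large $i$. By (\ref{eq-Dep}) and the last inequality in (\ref{eq-Norms}), the polynomial $Q_0(\zeta)=\sum_ja_*^{(j)}\zeta^j$ is good. By the first inequality in (\ref{eq-Norms}), if $Q$ is good, then so is $\zeta Q(\zeta)$.

Let us show that large roots can be removed. Assume that $Q(\zeta)=(\zeta-\zeta_0)Q_1(\zeta)$ is good and $|\zeta_0|\ge2$. The sequence $f=Q_1v$ satisfies $f_i=(f_{i+1}-(Qv)_i)/\zeta_0$. Hence, for every $k\ge1$,
\[
f_i=\zeta_0^{-k}f_{i+k}-\sum_{l=0}^{k-1}\zeta_0^{-l-1}(Qv)_{i+l}.
\]
By (\ref{eq-Norms}), the values $|f_{i+k}|_i$ are bounded, and $|(Qv)_{i+l}|_i\le\sigma C\alpha_i$ for large $i$. Letting $k\to\infty$, we get $|f_i|_i\le\sigma C\alpha_i$. Thus, $Q_1$ is good.

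We now remove from $Q_0$ all roots of modulus at least 2. The remaining factor is real, since conjugate roots are removed together. We make it monic and multiply it by a power of $\zeta$ to get degree $N$. The resulting polynomial $P_*$ is good, so $\beta_i=O(\alpha_i)$. All its roots have modulus less than 2, so $\|P_*\|_1\le3^N$.
\end{proof}

\section{Extrapolation Step}\label{sc-Ext}

The polynomial $P_*$ is unknown to us. It need not be unique, and we do not try to identify it. We show that any polynomial with bounded coefficients that fits $2N$ consecutive points also predicts the subsequent ones.

We call $(w_0,\dots,w_{2N-1})$ a {\em window at index $i$ of accuracy $\delta$} if
\[
\lambda_{t_{i+l}}(w_l)\le\delta,\qquad l=0,\dots,2N-1 .
\]
Given such a window, put $\hat v_l=t_{i+l}w_l$ for $l<2N$, and compute a solution $P$ of the problem
\begin{equation}\label{prob-Fit}
\min\Big\{\sum_{l=0}^{N-1}\|(P\hat v)_l\|_{w_0}^2:\ \ P\mbox{ is real, monic, of degree }N,\ \ \|P\|_2\le3^N\Big\}.
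\end{equation}
This is a linear least-squares problem over a Euclidean ball in $\R^N$. Note that $\|P\|_1\le\sqrt{N+1}\,3^N\le B$. We continue the sequence $\hat v$ by the recurrence and define the predicted points:
\begin{equation}\label{eq-Pred}
(P\hat v)_l=0\quad(l\ge N),\qquad\qquad \hat w_l=\hat v_l/t_{i+l}\quad(l\ge2N).
\end{equation}
For a jump of length $\Delta\ge2N$, the new window is $(\hat w_\Delta,\dots,\hat w_{\Delta+2N-1})$. It can be computed in $O(N^3\ln\Delta)$ arithmetic operations by repeated squaring of the companion matrix of $P$.

\begin{lemma}\label{lm-Jump}
Let Assumption \ref{as-Tame} hold, let $\Delta\ge2N$, and let the window at index $i$ have accuracy $\delta$. If
\[
\delta+\beta_i\le G^{-6\Delta},
\]
then $(\hat w_\Delta,\dots,\hat w_{\Delta+2N-1})$ is a window at index $i+\Delta$ of accuracy $G^{-\Delta}$.
\end{lemma}

\begin{proof}
Denote $\eta=\delta+\beta_i$, $|\cdot|=|\cdot|_i$, and
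\[
d_l=\hat v_l-v_{i+l},\qquad e_l=(Pv)_{i+l},\qquad l\ge0 .
\]
Note that $|d_l|_{i+l}=\|w_l-u_{i+l}\|_{u_{i+l}}$ for $l<2N$. Since $\delta\le\frac19$, it follows from (\ref{eq-Dist}) and (\ref{eq-Norms}) that
\begin{equation}\label{eq-Init}
|d_l|\le2\sigma\delta\quad(l<2N),\qquad\qquad |(P_*v)_{i+l}|\le\sigma\beta_i\quad(l\ge0).
\end{equation}

{\em The fit is accurate.} By (\ref{eq-Init}), we have $|(P_*\hat v)_l|\le\sigma\beta_i+2B\sigma\delta\le2B\sigma\eta$ for $l<N$. The polynomial $P_*$ is feasible for (\ref{prob-Fit}). By (\ref{eq-Dist}) and (\ref{eq-Dikin}), the norms $\|\cdot\|_{w_0}$ and $\|\cdot\|_{u_i}$ differ at most by the factor $\frac87$, and $(\frac87)^2<2$. Therefore,
\begin{equation}\label{eq-Fit}
|(P\hat v)_l|\le4\sqrt N\,B\sigma\eta\le B^2\sigma\eta
\end{equation}
for $l<N$. For $l\ge N$, this inequality holds by (\ref{eq-Pred}).

{\em The fitted recurrence remains accurate on the exact path.} For $l<N$, the inequalities (\ref{eq-Init}) and (\ref{eq-Fit}) give
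\[
|e_l|\le|(P\hat v)_l|+|(Pd)_l|\le2B^2\sigma\eta .
\]
Since $P$ and $P_*$ commute, for all $l\ge0$ we have
\[
|(P_*e)_l|=|(P(P_*v))_{i+l}|\le B\sigma\beta_i .
\]
Applying Lemma \ref{lm-Grow} from Section \ref{sc-App} to $P_*$ and $e$, we obtain $|e_l|\le2B^{l+2}\sigma\eta$ for all $l\ge0$.

{\em The prediction is accurate.} For all $l\ge0$, we now have
\[
|(Pd)_l|\le|(P\hat v)_l|+|e_l|\le3B^{l+2}\sigma\eta\le B^{l+3}\sigma\eta .
\]
By (\ref{eq-Init}) and Lemma \ref{lm-Grow}, applied to $P$ and $d$, we get $|d_l|\le B^{l+3}\sigma\eta$ for all $l\ge0$. Hence, for $l\ge2N$,
\[
4\|\hat w_l-u_{i+l}\|_{u_{i+l}}=4|d_l|_{i+l}\le4\sigma^2G^lB^{l+3}\eta\le G^{2l+3}\eta .
\]
In the new window, $l\le2\Delta-1$, so that $2l+3\le5\Delta$. Thus, the right-hand side is at most $G^{-\Delta}$. It remains to use (\ref{eq-Dikin}) and the second implication in (\ref{eq-Dist}).
\end{proof}

The problem (\ref{prob-Fit}) need not be solved exactly. Since $\frac32(\frac87)^2<2$, the proof works for any feasible $P$ whose objective value is within the factor $\frac94$ of the optimum.

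\section{Path-Following Scheme with Extrapolation}\label{sc-Met}

When extrapolation fails, we use the usual short steps. Let $m=\lceil10\sqrt{\bar\nu}\ln G\rceil$. A {\em short step} replaces $t$ by $t'=G^{-1/m}t$ and makes one Newton step for $\Phi_{t'}$. Note that
\[
\nabla\Phi_{t'}=\tfrac{t'}{t}\nabla\Phi_t+\big(1-\tfrac{t'}{t}\big)\nabla\Phi,\qquad 1-\tfrac{t'}t\le\tfrac1{10\sqrt{\bar\nu}} .
\]
Thus, $\lambda_t(u)\le\frac19$ implies $\lambda_{t'}(u)\le\frac19+\frac1{10}<\frac14$. By (\ref{eq-Newt}), after the Newton step the decrement is again at most $\frac19$. In $m$ short steps, we pass from $t_i$ to $t_{i+1}$.

\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
{\bf Initialization.} Starting from $u=0$ and $t=1$, make $(2N-1)m$ short steps. This gives a window at index $i_0=0$ of accuracy $\frac19$. Set $\Delta_0=2N$.

\smallskip
{\bf Iteration $k\ge0$.}
\begin{enumerate}
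\item Apply Newton steps to each point of the window until its accuracy is $\frac12G^{-12\Delta_k}$.
\item Solve the problem (\ref{prob-Fit}).
\item Try $\Delta=2\Delta_k,\ \Delta_k,\ \Delta_k/2,\dots,\ 2N$, in this order. Accept the first $\Delta$ for which $(\hat w_\Delta,\dots,\hat w_{\Delta+2N-1})$ is a window at index $i_k+\Delta$ of accuracy $G^{-\Delta}$. Set $\Delta_{k+1}=\Delta$.
\item If no trial is accepted, set $\Delta_{k+1}=2N$. Get a window at index $i_k+2N$ of accuracy $\frac19$ by $2Nm$ short steps from the last point of the current window.
\item Set $i_{k+1}=i_k+\Delta_{k+1}$.
\end{enumerate}
\end{minipage}}

\medskip
All values $\Delta_k$ have the form $2^j\cdot2N$ with integer $j\ge0$. The method does not use $P_*$, $\beta_i$, $\gamma$ or $\rho$. We measure its work by the number of Newton systems, counting also those needed for checking the decrements.

\begin{lemma}\label{lm-Work}
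The first $M$ iterations contain at most $2M$ trials, each requiring at most $2N$ Newton systems. After an accepted trial, Step 1 needs at most four Newton steps per point. In all other cases, it needs $O(m)$ steps per point.
\end{lemma}

\begin{proof}
The number of trials at iteration $k$ is $2+\log_2(\Delta_k/\Delta_{k+1})$. The sum of these numbers telescopes, and $\Delta_M\ge\Delta_0$.

After an accepted trial, each decrement satisfies $2\lambda\le2G^{-\Delta_k}\le G^{-3\Delta_k/4}$. By (\ref{eq-Newt}), four steps give $2\lambda\le G^{-12\Delta_k}$. In the other cases, $\Delta_k=2N$ and $2\lambda\le\frac14$. Then $O(\ln(N\ln G))$ steps are enough, and this is $O(m)$ since $N\le\ln G$.
\end{proof}

Let us start from the global bound. It does not need Assumption \ref{as-Tame}.

\begin{theorem}\label{th-Glob}
For any $\epsilon\in(0,1)$, the method generates a pair $(t,u)$ with $t\le\epsilon$ and $\lambda_t(u)\le\frac19$ after solving
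\[
O\Big(1+\sqrt{\nu}\,\ln\frac1\epsilon\Big)
\]
Newton systems. The constant in this bound is absolute.
\end{theorem}

\begin{proof}
Let $J=\ln\frac1\epsilon/\ln G$. Then $mJ\le11\sqrt{\bar\nu}\ln\frac1\epsilon$. If the required pair appears during the initialization, this takes at most $\lceil mJ\rceil$ short steps.

Otherwise, let it appear at iteration $k$. At the beginning of this iteration, the last point of the window has parameter greater than $\epsilon$. Since $i_k\ge2Nk$, we get
\[
N(k+1)\le i_k+2N-1<J .
\]
By Lemma \ref{lm-Work}, the initialization and the iterations $0,\dots,k$ require $O((k+1)Nm)=O(mJ)$ Newton systems.
\end{proof}

In this proof, all trial lengths are at most $2J$. Hence, the remaining work, namely the fit and the matrix powers, is also polynomial in $N$ and $\ln\frac1\epsilon$.

Now we can prove our main result. Denote by $\mu_k=t_{i_k}$ the parameter of the first point of the window at iteration $k$.

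\begin{theorem}\label{th-Loc}
Let Assumption \ref{as-Tame} hold. Then Step 4 is executed only finitely many times, and
\begin{equation}\label{eq-Super}
\mu_{k+1}/\mu_k\to0 .
\end{equation}
If, in addition, (\ref{eq-Gamma}) holds, then for all large $k$ we have
\begin{equation}\label{eq-Order}
\mu_{k+1}\le\mu_k^{\,1+\gamma/13}.
\end{equation}
In this case, the parameter $\epsilon\le e^{-e}$ is reached after
\begin{equation}\label{eq-LogLog}
C+O\Big(\frac N\gamma\,\ln\ln\frac1\epsilon\Big)
\end{equation}
Newton systems, where $C$ depends on the problem and the reference point, but not on $\epsilon$.
\end{theorem}

\begin{proof}
Define $\Delta_*(i)=\frac16\log_G\frac1{2\beta_i}$, with $\Delta_*(i)=+\infty$ if $\beta_i=0$. Consider a trial length $\Delta\le\min\{2\Delta_k,\Delta_*(i_k)\}$. After Step 1, the accuracy $\delta$ of the window satisfies
\[
\delta+\beta_{i_k}\le\tfrac12G^{-12\Delta_k}+\tfrac12G^{-6\Delta}\le G^{-6\Delta}.
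\]
By Lemma \ref{lm-Jump}, this length passes the test. The trial lengths decrease by the factor 2 down to $2N$, and we always have $\Delta_{k+1}\ge2N$. Therefore,
\begin{equation}\label{eq-Delta}
\Delta_{k+1}\ge\min\big\{2\Delta_k,\ \tfrac12\Delta_*(i_k)\big\},\qquad k\ge0 .
\end{equation}

Since $i_k\to\infty$, Theorem \ref{th-Rec} gives $\Delta_*(i_k)\to\infty$. Hence, by (\ref{eq-Delta}), $\Delta_k\to\infty$. This proves (\ref{eq-Super}), because $\mu_{k+1}/\mu_k=G^{-\Delta_{k+1}}$. It also shows that eventually $\Delta_{k+1}>2N$, so that Step 4 is not used any more.

Assume now that (\ref{eq-Gamma}) holds, and put $\alpha=\gamma/13\le\frac13$. Then $\Delta_*(i)\ge\frac\gamma6i-O(1)$, and so $\frac12\Delta_*(i_k)\ge\alpha i_k$ for all large $k$. Denote $q_k=\Delta_k/i_{k-1}$ for $k\ge2$. Since $i_k=i_{k-1}+\Delta_k$, the inequality (\ref{eq-Delta}) gives, for all large $k$,
\[
q_{k+1}\ge\min\Big\{\frac{2q_k}{1+q_k},\ \alpha\Big\}.
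\]
If $q_k\le\alpha$, the first term is at least $\frac32q_k$. If $q_k\ge\alpha$, it is at least $\alpha$. Thus, $q_k$ reaches the level $\alpha$ after finitely many iterations and never falls below it again. This means that $i_{k+1}\ge(1+\alpha)i_k$, which is (\ref{eq-Order}).

Finally, by (\ref{eq-Order}), we need a constant plus $O(\frac1\gamma\ln\ln\frac1\epsilon)$ iterations. By Lemma \ref{lm-Work}, apart from finitely many of them, they require on average $O(N)$ Newton systems each.
\end{proof}

Let us translate these results back to the problem (\ref{prob-PD}). Denote by $\xi_k=(x_k,s_k,y_k)$ the output of Lemma \ref{lm-Out} for the first point of the window at iteration $k$. Let $r_k=\|r(\xi_k)\|$ in any fixed norm.

\begin{corollary}\label{cor-Main}
Let the problem (\ref{prob-PD}) have an optimal pair, and let Assumption \ref{as-Tame} hold.
\begin{enumerate}
\item The sequence $\{\xi_k\}$ is bounded, all its limit points are optimal pairs, and $r_{k+1}/r_k\to0$. The initial residual is reduced by the factor $\epsilon$ after $O(\sqrt\nu\ln\frac{2D}\epsilon)$ Newton systems.
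\item If the structure is polynomially bounded, then $r_{k+1}=O(r_k^{\,1+\gamma/13})$.
\item In particular, for every SDP having an optimal pair, the residuals converge with Q-order at least $1+\frac1{13\rho}$, where $\rho$ is the ramification index of the path. The same is true for second-order cone and hyperbolic problems.
\item If the reference point $\tilde\xi$ satisfies the primal or the dual linear equations, then all $\xi_k$ satisfy them exactly. If it satisfies both, the above rates are those of the duality gap at strictly feasible points.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $r(\tilde\xi)\ne0$, since a strictly feasible point has a positive gap. By Lemma \ref{lm-Out}, $r(\xi_k)=\theta_kr(\tilde\xi)$ with $\frac1{3\bar\nu}\mu_k\le\theta_k\le2D\mu_k$, and the points $\xi_k$ are bounded. All statements now follow from Theorems \ref{th-Rec}, \ref{th-Glob} and \ref{th-Loc}.
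\end{proof}

Theorems \ref{th-Glob} and \ref{th-Loc} remain valid if there is no optimal pair. In any case, by (\ref{eq-Theta}), the computed value $\theta/(2t)$ is a lower bound for the size $D$ of every optimal pair.

\section{Conclusion}\label{sc-Conc}

We have shown that strict complementarity is not needed for superlinear convergence of a polynomial-time IPM. For SDP, it is enough that an optimal pair exists. For other cones, we need in addition only tameness of the barrier. The shifted barrier of \cite{Nes26} reduces the problem to following one path with a known starting point and well-behaved local norms. After that, the long steps come from a recurrence whose length is determined by the dimension alone.

Our results have the following limitations. The order $1+\gamma/13$ depends on the problem and can be very close to one. We give no bound for the moment when the superlinear phase starts; before it, the progress is guaranteed by Theorem \ref{th-Glob}. For barriers such as that of the exponential cone, we prove (\ref{eq-Super}), but not an order greater than one. One iteration uses on average $O(N)$ Newton systems, although the systems for different points of the window can be solved in parallel. Finally, the constants were chosen to simplify the proofs, and we did not study rounding errors.

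It would be interesting to know whether an order independent of the problem is possible with polynomial work per iteration.

\section{Appendix: Two Auxiliary Inequalities}\label{sc-App}

The first inequality is a version, with a slightly better constant, of the bound on Hessians in the Appendix of \cite{Nes26}.

\begin{lemma}\label{lm-Hess}
For all $z,z'\in\inter\K$ and all directions $h$, the local norms of $\Psi$ satisfy
\[
\|h\|_z\le\la-\nabla\Psi(z),z'\ra\,\|h\|_{z'} .
\]
\end{lemma}

\begin{proof}
We may assume that $\|h\|_{z'}=1$. Then $z'\pm h\in\K$. By (\ref{eq-Bar}),
\[
2\|h\|_z\le\|z'+h\|_z+\|z'-h\|_z\le2\la-\nabla\Psi(z),z'\ra . \qedhere
\]
\end{proof}

\begin{lemma}\label{lm-Grow}
Let $P$ be a monic polynomial of degree $N$ with $\|P\|_1\le B$. Assume that, in some norm, a sequence $f$ satisfies $|f_l|\le aB^l$ for $l<N$, and $|(Pf)_l|\le aB^l$ for all $l\ge0$. Then $|f_l|\le aB^l$ for all $l\ge0$.
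\end{lemma}

\begin{proof}
The absolute values of the non-leading coefficients of $P$ sum up to at most $B-1$. Hence, by induction,
\[
|f_{l+N}|\le aB^l+(B-1)aB^{l+N-1}\le aB^{l+N}. \qedhere
\]
\end{proof}

\end{document}
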